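\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Bexc}{B^{\rm exc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\mathrm{Var}\,}
\newtheorem{thm}{Theorem}
\newtheorem{crl}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{lmm}{Lemma}

\begin{document}
\title{Local time of the exploration process along curves,
and the geometry of causal triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joining the vertices in each layer of a uniform plane tree into a cycle leads to
the uniform causal triangulation, the basic model of two-dimensional Lorentzian
quantum gravity. We determine its metric up to constants: vertices which are $x$
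steps apart along a layer are at distance of order $x/(\log x)^{3/2}$. The
triangulation with $2n$ triangles, seen from a typical vertex at the scale
$\sqrt n/(\log n)^{3/2}$, has two-dimensional subsequential limits. Each of them
is a flat cylinder, with a deterministic norm and a circumference given by
Jeulin's local time identity. The proofs rest on a sharp estimate for the least
local time that a random walk spends on a curve of given total variation.
\end{abstract}

\section{Introduction}

The width process of a random tree counts the vertices in each layer. Here we ask
how wide a layer is when it is measured with a metric. We answer this for the
causal triangulation, a surface built from the layers of a tree, whose geometry
depends entirely on the answer. The main step is to understand the local time of
the exploration process along curves as well as along horizontal lines.

Let $\TT_n$ be a uniform plane tree with $n$ edges. Its exploration (contour)
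process $(H_t,0\le t\le 2n)$ is a simple random walk conditioned to stay
non-negative and end at $0$. Write $|v|$ for the height of a vertex and $Z_h$ for
the number of vertices of height $h$. Drmota and Gittenberger \cite{DG} proved
that, for the uniform topology,
\begin{equation}\label{profile}
\big(n^{-1/2}Z_{\lfloor a\sqrt n\rfloor},\,a\ge0\big)\xrightarrow{d}
\big(\sqrt2\,W(\sqrt2\,a),\,a\ge0\big).
\end{equation}
Here $W$ is the continuous occupation density of $2\Bexc$, and $\Bexc$ is standard
Brownian excursion. Thus $W$ is the width process of the Brownian continuum random
tree. Put $\bar W(a)=\int_0^aW$. Jeulin's identity \cite{J} says that
$W\circ\bar W^{-1}$ is again a standard excursion. This form of it is due to
Aldous, Miermont and Pitman \cite[Theorem 2]{AMP}, who extended it to every
inhomogeneous continuum random tree. So if $v_n$ is a uniform vertex of $\TT_n$
and $U$ is an independent uniform variable on $[0,1]$, then
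\begin{equation}\label{jeulin}
n^{-1/2}Z_{|v_n|}\xrightarrow{d}\sqrt2\,\Bexc_U .
\end{equation}

Now join the vertices of each layer into a cycle, add one vertex above the top
layer, and triangulate the strips between layers as in Section \ref{sec-con}. The
result $\CC_n$ is the \emph{uniform causal triangulation} of the sphere with $2n$
triangles, introduced by Ambj{\o}rn and Loll \cite{AL} as a model of random
space-time. Write $d$ for its graph distance. The continuum limit usually
associated with this model is the width process in (\ref{profile}), which says
nothing about distances within a layer. Curien, Hutchcroft and Nachmias
\cite{CHN} discovered that these are much shorter than the layer itself. For the
causal maps of critical finite-variance trees, they proved that the layer at
height $r$, which has about $r$ vertices, has diameter $o(r)$ and at least
$r\exp(-O(\sqrt{\log r}))$. So the natural rescaling collapses the surface to a
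segment. The true size of the layers, and the geometry seen at that size, were
left undetermined.

\subsection{Statement of results}

For vertices $u,v$ of $\TT_n$ with $|u|\le|v|$, let $x(u,v)$ be the number of
steps along the cycle at height $|u|$ between $u$ and the ancestor of $v$ at that
height, going the shorter way round.

\begin{thm}\label{T1}
For each $\kappa>0$ there are constants $0<c<C<\infty$ such that the following
holds for large $n$, with probability at least $1-n^{-10}$. All $u,v$ with
$|u|\le|v|$ and $x(u,v)\ge n^\kappa$ satisfy
\[
c\left(|v|-|u|+\frac{x(u,v)}{(\log n)^{3/2}}\right)\le d(u,v)\le
C\left(|v|-|u|+\frac{x(u,v)}{(\log n)^{3/2}}\right).
\]
\end{thm}

The layers therefore have diameter of order
\[
R_n:=\sqrt n/(\log n)^{3/2}.
\]
At this scale a surface appears, and it is flat. Given a norm on $\R^2$ and $w>0$,
the \emph{flat cylinder} of width $w$ is the quotient of the normed plane by the
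translations in $w\Z\times\{0\}$, with any of its points as base point.

\begin{thm}\label{T2}
Every sequence $n\to\infty$ has a subsequence for which there is a deterministic
norm on $\R^2$ with the following property. Along the subsequence,
$(\CC_n,R_n^{-1}d,v_n)$ converges in distribution, in the local pointed
Gromov--Hausdorff topology, to the flat cylinder of width $\sqrt2\,\Bexc_U$. These
norms are all within absolute constant factors of the Euclidean norm.
\end{thm}

We do not prove that the norm is independent of the subsequence. A conjectured
formula for it is given in Section \ref{sec-misc}.

The \emph{uniform infinite causal triangulation} \cite{DJW} is built in the same
way from the critical geometric Galton--Watson tree conditioned to survive. There
$Z_r/r$ converges in distribution to a Gamma$(2)$ variable. Let ${\rm diam}_r$ be
the largest distance between two vertices of height $r$.

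\begin{crl}\label{C1}
There are constants $0<c<C<\infty$ such that in the uniform infinite causal
triangulation, almost surely for all large $r$,
\[
c\,Z_r/(\log r)^{3/2}\le{\rm diam}_r\le C\,Z_r/(\log r)^{3/2}.
\]
\end{crl}

Balls around the root grow quadratically. Typical balls are larger.

\begin{crl}\label{C2}
Let $n^\kappa\le r_n=o(R_n)$. With probability tending to one, the ball of radius
$r_n$ around $v_n$ has between $c\,r_n^2(\log r_n)^{3/2}$ and
$C\,r_n^2(\log r_n)^{3/2}$ vertices, where $c,C>0$ depend only on $\kappa$.
\end{crl}

All this comes from a statement about simple random walk $H$ on $\Z$. A
\emph{curve} on a time interval $[t_0,t_1]$ is a map $y$ from its integer points
to $\Z$. It is \emph{crossed} at time $t\in[t_0,t_1)$ if
$\{H_t,H_{t+1}\}=\{y_t-1,y_t\}$. Let $L(y)$ be the number of crossings, which is
the local time of $H$ on $y$, and let $V(y)=\sum|y_{t+1}-y_t|$. The constant curve
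equal to $h$ is \emph{line $h$}. Let $T_x$ be the time at which the $x$-th
crossing of line $0$ is completed. In the next theorem curves may depend on the
whole walk.

\begin{thm}\label{T3}
There is $C<\infty$, and for each $Q\ge1$ there is $c_Q>0$, such that for all large
$x$ and every starting point $H_0$, each of the following has probability at least
$1-x^{-Q}$.

{\rm(a)} Every curve on $[0,T_x]$ with $|y_0|+V(y)\le c_Q\,x/(\log x)^{3/2}$ has
$L(y)\ge x/4$.

{\rm(b)} Some curve on $[0,T_x]$ with $y_0=y_{T_x}=0$ has
$L(y)+V(y)\le Cx/(\log x)^{3/2}$.
\end{thm}

\subsection{Discussion}

Here is the reason for the exponent. Suppose that, after optimizing on the first
$k$ dyadic scales, one crossing effectively costs $g$. Then moving with slope $s$
costs about $g+s^2/g$ per crossing. On the next scale, insert a triangular bump
which changes the slope by $\alpha$ over $m$ crossings. It costs $\alpha^2m/g$. By
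Tanaka's formula it changes the number of crossings by about
$\pm\sqrt\alpha\,m$, and we keep it when the sign is favourable. The best choice
$\alpha\approx g^{4/3}$ saves $g^{5/3}$ per crossing. So $dg/dk\approx-g^{5/3}$,
and $g\approx k^{-3/2}$.

The exponent is twice the $3/4$ in the grid matching theorem of Leighton and Shor
\cite{LS}. The two multiscale ideas we use come from that theory: orthogonality of
successive slope corrections for one bound, and successive triangular bumps for
the other. See Talagrand \cite{T}, and Ding and Wirth \cite{DW} and Otto, Palmieri
and Wagner \cite{OPW} for related variational problems. In those problems a curve
moves through a fixed additive noise. Here the only natural coordinate along a
curve is its own local time, which is also the quantity being minimized. We handle
this with adapted curves that move linearly in their own local time, a discrete
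relative of the skew Brownian flows of Burdzy and Chen \cite{BC}. The
\emph{largest} Brownian local time on H\"older curves was studied by Bass and
Burdzy \cite{BB}.

Sections \ref{sec-con} and \ref{sec-rul} set up the tools. Sections
\ref{sec-dist} and \ref{sec-flat} deduce the other results from Theorem \ref{T3},
which is proved in Section \ref{sec-lt}. Unless stated otherwise, $c$ and $C$ are
positive absolute constants which may change from line to line.

\section{Constructing $\CC_n$ from the exploration process}\label{sec-con}

Given a path $H$ with steps $\pm1$, we put lengths on the edges of the grid of
points $(t,h)$. Vertical edges have length $1$. The edge from $(t,h)$ to $(t+1,h)$
has length $1$ if $(H_t,H_{t+1})=(h,h-1)$, and length $0$ otherwise. Write $d$ for
the resulting pseudo-metric.

When $H$ is the exploration process of $\TT_n$, take $t\in\Z/2n\Z$ and
$0\le h\le\max H+1$. Contract the edges of length $0$, and collapse the faces which
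become two-sided. The bottom and top rows become single vertices, and every other
row $h$ becomes a cycle with $Z_h$ vertices. For $h\le H_t$, the point $(t,h)$ is
identified with the ancestor at height $h$ of the vertex visited at time $t$. Each
down-step of $H$ leaves one horizontal edge, with a triangle on either side. This
triangulation is $\CC_n$, and $d$ is its graph distance. The construction is the
standard bijection between plane trees and rooted causal triangulations
\cite{DGK,MYZ,DJW}.

Let $L^\downarrow(y)$ count the crossings of $y$ by down-steps. Up- and
down-crossings alternate while $y$ is constant, so
\begin{equation}\label{updown}
L^\downarrow(y)\le L(y)\le2L^\downarrow(y)+V(y)+1 .
\end{equation}

\begin{lmm}\label{Lcurve}
If time runs over an interval of $\Z$, heights run over $\Z$, and $t\le t'$, then
\[
d\big((t,h),(t',h')\big)=\min\big\{|y_t-h|+V(y)+L^\downarrow(y)+|y_{t'}-h'|\big\},
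\]
the minimum being over curves on $[t,t']$. In $\CC_n$ the distance is the smaller of
the two such minima given by the two arcs of $\Z/2n\Z$ between $t$ and $t'$.
\end{lmm}

\begin{proof}
A curve defines a grid path of the stated length. In $\CC_n$ we first truncate it
to $[0,\max H+1]$, which increases none of the terms. Conversely, given a grid
path, let $y_r$ be the height at which it first steps from column $r$ to column
$r+1$, and put $y_{t'}=h'$. These steps occur in order, so the stated quantity is
at most the length of the path. In $\CC_n$, first lift the time coordinate to
$\Z$. The lifted path, reversed if necessary, traverses one of the two arcs from
left to right.
\end{proof}

\section{Rulers}\label{sec-rul}

In this section $H$ is simple random walk with an arbitrary starting point. All
estimates are uniform in that point, so they also hold conditionally at stopping
times.

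Summing the increments of $|H_t-y_t+\frac12|$ gives Tanaka's formula. For two
curves on $[t_0,t_1]$ it yields
\begin{equation}\label{tanaka}
|L(y')-L(y)-M|\le|y'_{t_0}-y_{t_0}|+|y'_{t_1}-y_{t_1}|+V(y)+V(y'),
\end{equation}
where
\[
M=2\sum_{t_0\le t<t_1}\big(1_{\{H_t\ge y_t\}}-1_{\{H_t\ge y'_t\}}\big)(H_{t+1}-H_t).
\]
For adapted curves $M$ is a martingale in $t_1$, with increments $0$ or $\pm2$. If
$|y'_t-y_t|\le B$, the increment at $t$ vanishes unless $|H_t-y_t+\frac12|\le B$.

The \emph{ruler} with origin $a\in\R$ and slope $s\in[-1,1]$, started at a given
stopping time, is the adapted curve
\[
y_t=\lfloor a_t\rfloor,\qquad a_t=a+s\ell_t,
\]
where $\ell_t$ counts the crossings of $y$ itself from the start until just before
time $t$. We call $a_t$ its \emph{height} and $\ell_t$ its \emph{count}. Its
variation up to time $t$ is at most $|s|\ell_t+1$.

\begin{lmm}\label{Locc}
Let $1\le B\le m$. For a ruler $y$, let $A$ be the number of times $t$ with
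$\ell_t\le m$ and $|H_t-y_t+\frac12|\le B$. Then $P(A>CBm)\le e^{-m/B}$ and
$EA^2\le CB^2m^2$.
\end{lmm}

\begin{proof}
Between crossings, $|H-y+\frac12|+\frac12$ is a simple random walk on the positive
integers, killed at $0$. Its Green function is $2\min(z,z')$. So, started from
$z$, it spends in $[1,B+1]$ a time $A'$ of mean at most $CB\min(z,B)$. This is at
most $CB^2$ for all $z$, so the Markov property (Khas'minskii's argument) gives
\[
E\exp(cA'/B^2)\le1+C\min(z,B)/B .
\]
Every period except the first starts at some $z\le2$. Hence
$E\exp(cA/B^2)\le\exp(Cm/B)$. Markov's inequality gives the first claim. Jensen's
inequality gives $E\exp(cA/(Bm))\le C$, and hence the second.
\end{proof}

\begin{lmm}\label{Lcomp}
Start two rulers at the same time, with origins $a,a'$, slopes $s,s'$ and counts
$\ell,\ell'$. Suppose that $|s|,|s'|\le\eta\le1/24$, that $b\le m$, and that
\[
|a-a'|+m|s-s'|+1\le\eta b .
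\]
Then
\[
P\big(|\ell'_t-\ell_t|>b\text{ for some $t$ with }\ell_t\le m\big)
\le C\exp\big(-cb/(\eta m)\big).
\]
\end{lmm}

\begin{proof}
We may assume $b\ge24\eta m$. On the event in question, let $\rho$ be the first
time with $|\ell'-\ell|>b$. Up to that time
\[
|a'_t-a_t|=|a'-a+(s'-s)\ell_t+s'(\ell'_t-\ell_t)|\le2\eta b,
\]
so $|y'-y|\le B:=3\eta b$. Also $V(y)+V(y')\le6\eta m$. The right side of
(\ref{tanaka}) is thus at most $b/2$, and $|M|\ge b/2$ at time $\rho$.

Observed at its non-zero increments, $M$ is twice a simple random walk. By Lemma
\ref{Locc}, the probability is at most $e^{-m/B}+2\exp(-cb^2/(Bm))$. Both terms
have the required form, because $b\le m$.
\end{proof}

\section{Distances in the triangulation}\label{sec-dist}

\subsection{Proof of Theorem \ref{T1}}

A walk of $2n$ steps is a non-negative bridge with probability at least
$cn^{-3/2}$. Apply Theorem \ref{T3} with $Q=30/\kappa$ (we may assume $\kappa\le1$),
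and take a union bound over the $O(n^3)$ choices of a starting time, a line and a
number of crossings. With probability at least $1-n^{-10}$, the exploration process
of $\TT_n$ has the following property. On every interval $[t_0,t_1]\subset[0,2n]$
which contains $x'\ge n^{\kappa/2}$ crossings of some line $h$ and ends with one,
(a) and (b) hold with $x'$ in place of $x$ and line $h$ in place of line $0$. We
work on this event, and let constants depend on $\kappa$.

Suppose first that $|u|=|v|=h$ and $x=x(u,v)\ge n^\kappa$. Represent $u,v$ by grid
points. Both arcs of $\Z/2n\Z$ between them contain at least $x$ down-crossings of
line $h$, and one contains exactly $x$. Cutting an arc at time $0$ leaves at most
two intervals.

For the upper bound use the arc with $x$ down-crossings. On each of its intervals,
follow the curve given by (b) until the last crossing of line $h$, and then the
line. If the interval has fewer than $n^{\kappa/2}$ crossings, follow the line
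throughout. Lemma \ref{Lcurve} gives $d(u,v)\le Cx/(\log n)^{3/2}$.

For the lower bound take the optimal curve in Lemma \ref{Lcurve}. Restrict it to
an interval $[t_0,t_1]\subset[0,2n]$ which contains $x'=\lceil x/2\rceil$
crossings of line $h$ and ends with one. There $|y_{t_0}-h|+V(y)\le d(u,v)$, and
$L(y)\le3d(u,v)$ by (\ref{updown}). So (a) gives
\[
d(u,v)\ge\min\big(c_Q\,x'/(\log x')^{3/2},\ x'/12\big)\ge cx/(\log n)^{3/2}.
\]

In general, let $v'$ be the ancestor of $v$ at height $|u|$. Then
$d(v,v')=|v|-|u|\le d(u,v)$. Hence $d(u,v)$ lies between one third of
$d(u,v')+|v|-|u|$ and that sum itself. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $P$ be the law of the critical geometric Galton--Watson tree, and $P_\infty$
its law conditioned to survive. On the first $k$ generations
$dP_\infty=Z_k\,dP$. Since $P(Z_r=j)\le r^{-2}$ for $j\ge1$, the probabilities
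$P_\infty(Z_r<r^{1/3})\le Cr^{-4/3}$ are summable.

Let $F_r$ be the event that $Z_{2r+1}>0$, $Z_r\ge r^{1/3}$, and the asserted
inequalities fail. Vertices of height $r$ are within distance $2r$ of each other,
so $F_r$ depends only on the first $2r+1$ generations. Under $P$ the tree has more
than $r^{20}$ edges with probability at most $Cr^{-10}$. Given that it has $n$
edges, with $r\le n\le r^{20}$, it is distributed as $\TT_n$. Theorem \ref{T1}
with $\kappa=1/200$ then gives $P(F_r)\le Cr^{-10}$, for suitable constants in the
definition of $F_r$. Since $EZ_{2r+1}^2\le Cr$, the Cauchy--Schwarz inequality
gives $P_\infty(F_r)\le Cr^{-9/2}$. Apply the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Put $\lambda=(\log n)^{3/2}$ and $r=r_n$, and use Theorem \ref{T1} with exponent
$\kappa/2$. The ball meets at most $2r+1$ layers. In each, any two of its vertices
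are within $Cr\lambda$ steps along the cycle. This gives the upper bound.

In each of the $\lfloor r/2\rfloor$ layers below $v_n$, the ball contains all
vertices within $cr\lambda$ steps of the ancestor of $v_n$. Since
$r\lambda=o(\sqrt n)$, (\ref{profile}) and (\ref{jeulin}) show that with
probability tending to one each of these layers has at least $r\lambda$ vertices.
\end{proof}

\section{Flat limits}\label{sec-flat}

\subsection{The unconditioned walk}

Let $H$ be simple random walk, and consider the grid $\{0,1,\ldots\}\times\Z$. Let
$N_h(t)$ count the steps from $h$ to $h-1$ before time $t$. For large $x$ put
\[
R=x/(2\log x)^{3/2},\qquad \pi(t,h)=\big(N_0(t)/x,\ h/R\big),
\]
and let $\BB_S$ be the set of grid points which $\pi$ maps into
$[0,S]\times[-S,S]$. Below, $o(1)$ denotes a quantity which tends to $0$ in
probability as $x\to\infty$, for fixed $S$ and uniformly in $H_0$.

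\begin{prp}\label{Pflat}
Every sequence $x\to\infty$ has a subsequence for which there is a norm on $\R^2$
such that, for each $S$,
\[
\max_{p,p'\in\BB_S}\big|R^{-1}d(p,p')-\|\pi(p)-\pi(p')\|\big|=o(1).
\]
The norm satisfies $c|z|\le\|z\|\le C|z|$ and $\|(u,a)\|\ge|a|=\|(0,a)\|$.
\end{prp}

\begin{proof}
\emph{Step 1: comparison with the Euclidean metric.} Apply Lemma \ref{Lcomp} to
lines $0$ and $h$, where $|h|\le SR$, with $m=2Sx+2$, $b=\eps x$ and
$\eta=(SR+1)/b$. The bound is $C\exp(-c'(\log x)^{3/2})$, with $c'$ depending on
$\eps$ and $S$. Summing over $h$ gives
\begin{equation}\label{rows}
\max_{(t,h)\in\BB_S}|N_h(t)-N_0(t)|/x=o(1).
\end{equation}
Next apply Theorem \ref{T3} with $Q=7$ to each line $|h|\le SR$, starting from
each of its first $3Sx$ crossings, for each number of crossings between $\sqrt x$
and $3Sx$. Arguing as in the proof of Theorem \ref{T1} and using (\ref{rows}), we
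get, uniformly over $p,p'\in\BB_S$,
\begin{equation}\label{bilip}
c|\pi(p)-\pi(p')|-o(1)\le R^{-1}d(p,p')\le C|\pi(p)-\pi(p')|+o(1).
\end{equation}

\emph{Step 2: concentration.} Let $H_0=-1$, and let $\tau(u)$ be the first time
$N_0$ equals $\lfloor ux\rfloor$. For $z=(u,a)$ with $u\ge0$ put
\[
D(z)=\min\big(S,\ R^{-1}d\big((0,0),(\tau(u),\lfloor aR\rfloor)\big)\big).
\]
Here $S=C|z|+1$, so by (\ref{bilip}) the truncation has no effect with probability
tending to one. We claim that $\Var D(z)\to0$.

Fix $K$ and cut the walk at the times $\tau(iu/K)$, $0\le i\le K$. This gives $K$
independent blocks, each starting and ending at $-1$. They determine $D=D(z)$, by
Lemma \ref{Lcurve}. Let $D^{(i)}$ be the value after resampling block $i$.

If $D<S$, an optimal curve stays in $[-SR,SR]$. Say it enters block $i$ at height
$h$ and leaves it at height $h'$. It then pays at least $|h-h'|$ there. In the new
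block we can instead go from the first column to the last, both at height $h$, and
then move vertically to $h'$. By (\ref{bilip}) the first part has length at most
$(Cu/K+o(1))R$, uniformly in $h$. So $(D^{(i)}-D)^+\le Cu/K+o(1)$, and this
variable is at most $S$. The Efron--Stein inequality gives
\[
\limsup\Var D\le\limsup\sum_iE\big[((D^{(i)}-D)^+)^2\big]\le Cu^2/K .
\]
Let $K\to\infty$.

\emph{Step 3: translation invariance.} Pass to a subsequence along which
$ED(z)\to\rho(z)$ for all rational $z$. By (\ref{bilip}), $\rho$ extends to a
Lipschitz function on the half-plane $u\ge0$. Extend it to $\R^2$ by
$\rho(-z)=\rho(z)$. This is consistent, since $\rho(0,a)=|a|$.

Now let $H_0$ be arbitrary, and take rational points $(u,a)$ and $(u',a')$ with
$0\le u<u'$. Put $h=\lfloor aR\rfloor$. Let $t$ be the time at which $N_h$ reaches
$\lfloor ux\rfloor+1$, and $t'$ the time at which it has increased by a further
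$\lfloor(u'-u)x\rfloor$. By Step 2 and the strong Markov property at $t$,
\[
R^{-1}d\big((t,h),(t',h+\lfloor(a'-a)R\rfloor)\big)=\rho(u'-u,a'-a)+o(1).
\]
By (\ref{rows}), the images of these two grid points under $\pi$ converge to
$(u,a)$ and $(u',a')$. Using a finite net and (\ref{bilip}), we obtain the asserted
uniform approximation with $\rho$ in place of the norm. In particular $\rho$ is
subadditive, $c|z|\le\rho(z)\le C|z|$, and $\rho(u,a)\ge|a|$.

\emph{Step 4: $\rho$ is a norm.} By subadditivity and continuity,
\[
\|z\|:=\lim_{t\downarrow0}\rho(tz)/t=\sup_{t>0}\rho(tz)/t
\]
exists. It is a norm, and $\rho\le\|\cdot\|$. The convergence is uniform on the
unit circle, because the functions $\rho(t\,\cdot)/t$ are uniformly Lipschitz.

By Lemma \ref{Lcurve} and (\ref{bilip}), points of $\BB_S$ are joined by shortest
paths which stay in some fixed $\BB_{S'}$. Cut such a path into $j$ nearly equal
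parts and pass to the limit. This shows that any $z$ can be written as
$z_1+\cdots+z_j$ with $\rho(z_i)=\rho(z)/j$. Given $\eps>0$, for large $j$ we get
\[
\rho(z)=\sum_i\rho(z_i)\ge(1-\eps)\sum_i\|z_i\|\ge(1-\eps)\|z\| . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Take $x=\sqrt n$, so that $R=R_n$, and pass to a subsequence as in Proposition
\ref{Pflat}. Fix $\eps>0$ and a deterministic height
$h_0\in[\eps\sqrt n,\eps^{-1}\sqrt n]$. Define $\pi$ using line $h_0$ in place of
line $0$, and put $w=Z_{h_0}/\sqrt n$. By (\ref{profile}), $\max_hZ_h/\sqrt n$ is
tight.

We first transfer the proposition to the exploration process. After rescaling this
process converges to Brownian excursion \cite{K}. So for small $\delta$, with
probability close to one, it stays below $\eps\sqrt n/2$ outside the interval
$I=[\delta n,(2-\delta)n]$. On that event no line within $SR$ of $h_0$ is crossed
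outside $I$.

By the ballot theorem, a walk from $z\ge0$ stays non-negative for $k$ steps and
ends at $0$ with probability at most $C/k$. This probability is of order $1/k$
when $z$ is of order $\sqrt k$ and has the right parity. Hence, given a starting
value of order $\sqrt n$, the exploration process on $I$ has a bounded density
with respect to simple random walk. Letting $\delta\to0$, we conclude that
(\ref{rows}) and Proposition \ref{Pflat} hold for the exploration process,
uniformly in $h_0$, with time running over the interval $[0,2n]$.

It remains to identify column $0$ with column $2n$. Let $p$ precede $p'$, with
$\pi(p)=(u,a)$ and $\pi(p')=(u',a')$. By Lemma \ref{Lcurve}, a shortest path in
$\CC_n$ either joins them directly or passes once through that column. In the
second case we minimize over the height at which it does so. Thus, uniformly for
$|a|,|a'|\le S$,
\[
R_n^{-1}d(p,p')=\min\big(\|(u'-u,a'-a)\|,\ \|(u'-u-w,a'-a)\|\big)+o(1).
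\]
The minimum is the distance in the flat cylinder of width $w$, because
$u\mapsto\|(u,a)\|$ is convex and least at $u=0$. When $w\ge\eps$, (\ref{rows})
shows that all rows within $SR$ of $h_0$ are present in $\CC_n$. Their image under
$\pi$ is then asymptotically dense in the band $|a|\le S$ of the cylinder.

Finally take $h_0=|v_n|$. Given the tree, this equals $h$ with probability
$Z_h/(n+1)$. The estimates above are uniform over $O(\sqrt n)$ heights, and
$\max_hZ_h/\sqrt n$ is tight, so they hold at this random height too, outside an
event whose limiting probability vanishes with $\eps$. The cylinder is homogeneous,
so the position of $v_n$ in its layer is irrelevant. The limit of $w$ is given by
(\ref{jeulin}). \qed

\section{Local time along curves}\label{sec-lt}

\subsection{Proof of Theorem \ref{T3}(a)}

We approximate an arbitrary curve by rulers on finer and finer dyadic scales.
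These approximations anticipate the walk. So we describe each of them by a list of
integers, and first prove an estimate which holds for all lists at once.

Let $\eps>0$ be small, to be chosen in terms of $Q$, and put
\[
\omega=\eps/\sqrt{\log x},\qquad m_k=2^{-k}x .
\]
Let $J$ be the least $k$ with $\omega^3m_k\le1$. For large $x$ we have
$1\le J\le2\log x$, and $\omega^3m_k>1/2$ for all $k\le J$.

\medskip\noindent\emph{Codes.} A \emph{code} $w$ is a subtree of the binary tree,
containing the root and of height at most $J$, with three integers $p_u,q_u,r_u$
at each non-root node $u$. Its size is
\[
|w|=\sum_u\big(\log(2+|p_u|)+\log(2+|q_u|)+\log(2+|r_u|)\big).
\]
A code assigns to each of its nodes an interval $I_u=[t_u,t'_u]$, a ruler started
at $t_u$ with origin $a_u$ and slope $s_u$, and an integer $j_u$, as follows.

The root gets $[0,T_x]$, line $0$, and $j=\lfloor\omega^{-2}\rfloor$. Let $v$ be a
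node of generation $k-1$. Split $I_v$ at the first time its ruler has count at
least $j_v\omega^2m_k$, or at $t'_v$ if there is no such time. Give the two parts
to the two children of $v$. If a child $u$ belongs to $w$, let $\hat a_u$ be the
height of the ruler of $v$ at time $t_u$, and put
\[
a_u=\omega^4m_k\big(\lceil\hat a_u/(\omega^4m_k)\rceil+p_u\big),\qquad
s_u=s_v+\omega^4q_u,\qquad j_u=j_v+r_u .
\]
We only admit codes with $|s_u|\le2\omega^3$ for all $u$. For a fixed code, all
the $t_u$ and $t'_u$ are stopping times.

Count the crossings of the rulers of $u$ and $v$ from time $t_u$. Let $D_u$ be the
largest absolute difference of the two counts during $I_u$, while the count for
$v$ is at most $3m_k$. Put
\[
\beta_u=1+|p_u|+3|q_u|+\frac1{\omega^4m_k},\qquad
\zeta_u=\big(\omega^{-2}\min(D_u/m_k,1)-\beta_u\big)^+ .
\]

\begin{lmm}\label{Lcode}
For large $x$, with probability at least $1-x^{-Q}$, every $1\le k\le J$ and every
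code $w$ of height at most $k$ satisfy
\[
\sum_{u\in w,\ |u|=k}\zeta_u\le C\big(|w|+Q\log x\big).
\]
\end{lmm}

\begin{proof}
Fix $w$ and a node $u$ of generation $k$. By the definition of $\beta_u$,
\[
|a_u-\hat a_u|+3m_k|s_u-s_v|+1\le\omega^4m_k\beta_u .
\]
The event $\{\zeta_u>z\}$ is empty unless $b:=\omega^2m_k(\beta_u+z)<m_k$. In that
case Lemma \ref{Lcomp}, with $m=3m_k$ and $\eta=\omega^2$, bounds its probability
given the past at $t_u$ by $Ce^{-cz}$. So for a suitable $c$, the conditional mean
of $e^{c\zeta_u}$ is at most $2$.

The intervals in one generation follow one another in time, and $\zeta_u$ is known
at time $t'_u$. Hence $E\exp(c\sum_{|u|=k}\zeta_u)\le e^{|w|}$. There are at most
$4^i$ binary trees with $i$ nodes, so $\sum_we^{-C|w|}\le C$ for large $C$.
Markov's inequality and a union bound over $w$ and $k$ finish the proof.
\end{proof}

\noindent\emph{The code of a curve.} From now on we work on the event of Lemma
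\ref{Lcode}, and the argument is deterministic. Let $y$ be a curve on $[0,T_x]$
with
\[
|y_0|+V(y)\le\eps\omega^3x=\eps^4x/(\log x)^{3/2}.
\]
We build its code recursively. For a node $u$ of generation $k$ which has been
given an interval, put
\[
\sigma_u=\frac{y(t'_u)-y(t_u)}{\omega^3m_k}.
\]
For a node in the code, let $\mu_um_k$ be the number of crossings of its ruler
during $I_u$. Call $u$ \emph{good} if it is in the code and $\mu_u\in[\frac12,2]$.
The root is good, with $\mu=1$.

Let $v$ be a good node of generation $k-1<J$. A child $u$ of $v$ is put in the
code exactly when $|\sigma_u|\le1$. Its three integers are chosen so that
\begin{itemize}
\item $a_u$ is the least multiple of $\omega^4m_k$ which is at least $y(t_u)$;
\item $s_u$ is $\omega^3\sigma_u/\mu_v$, rounded towards zero to a multiple of
$\omega^4$;
\item $j_u=\lfloor\mu_u/\omega^2\rfloor$ if $u$ is good, and $r_u=0$ otherwise.
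\end{itemize}
Put $\delta_u=\min(|\mu_u-\mu_v|,1)$. We need three inequalities.

First, by the choice of $j_u$,
\begin{equation}\label{i1}
|r_u|\le1+2\delta_u/\omega^2 .
\end{equation}

Second, $\omega^2m_k\ge1$. So in each of the two parts of $I_v$, the number of
crossings of the ruler of $v$ is within $\omega^2m_k$ of $\mu_vm_k$, and in
particular at most $3m_k$. Hence $|\mu_u-\mu_v|\le D_u/m_k+\omega^2$, and
\begin{equation}\label{i2}
\delta_u\le\omega^2(1+\beta_u+\zeta_u).
\end{equation}

Third, $\beta_u\le C/\omega$ when $k=1$, while for $k\ge2$
\begin{equation}\label{i3}
\beta_u\le C\left(1+\frac{|\sigma_u-\sigma_v|+\delta_v}{\omega}
+\frac1{\omega^4m_k}\right).
\end{equation}
The case $k=1$ follows from $|y|\le\eps\omega^3x$ and $|s_u|\le2\omega^3$. For
$k\ge2$ we have
\[
s_v=\omega^3\big(\sigma_v/\mu_v+O(\delta_v+\omega)\big),
\]
which gives the bound on $q_u$. If $u$ is the first child, then $\hat a_u=a_v$ and
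$p_u=O(1)$. If $u$ is the second child, then
\[
\hat a_u=y(t_v)+\omega^3m_k\big(\sigma_v+O(\delta_v+\omega)\big),\qquad
y(t_u)=y(t_v)+\omega^3m_k(2\sigma_v-\sigma_u),
\]
which gives the bound on $p_u$.

\medskip\noindent\emph{Summing over scales.} For a quantity $X_u$ write
$\av X=\sum2^{-|u|}X_u$, the sum being over non-root nodes of the code. Thus
$\av1\le J$.

The value $\sigma_v$ is the average of the values at the two children of $v$. So
$\sigma$ is a martingale along a uniformly random branch. Stop it at the first node
which is not good, or has generation $J$, or whose children differ from it by more
than $2$. The stopped martingale is bounded by $3$, and its increments include all
those leading to nodes of the code. Hence $\av{(\sigma_u-\sigma_v)^2}\le9$, and by
Cauchy--Schwarz $\av{|\sigma_u-\sigma_v|}\le3\sqrt J$. Also
$\sum_{k\le J}(\omega^4m_k)^{-1}\le4/\omega$. Therefore (\ref{i3}) gives
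\begin{equation}\label{sumbeta}
\av\beta\le C\big(J+\sqrt J/\omega+\av\delta/\omega\big).
\end{equation}

Apply Lemma \ref{Lcode} to the code truncated at generation $k$, multiply by
$2^{-k}$, and sum over $k$. A node $u$ then contributes its share of the size with
total weight at most $2\cdot2^{-|u|}$. Using (\ref{i1}) we get
\[
\av\zeta\le C\big(\av\beta+\av{\log(1+\delta/\omega^2)}+Q\log x\big).
\]
Insert this in (\ref{i2}). Since $C\log(1+z)\le z/2+C'$ and $\beta\ge1$, the
logarithm can be absorbed in the left side. With (\ref{sumbeta}) this gives
\[
\av\delta\le C\omega^2\big(\av\beta+Q\log x\big)
\le C\big(\omega^2J+\omega\sqrt J+\omega\av\delta+Q\eps^2\big).
\]
So $\av\delta\le C(\eps+Q\eps^2)$. Choose $\eps\le1/8$ so small that
$\av\delta\le1/8$.

Follow a uniformly random branch for as long as its nodes are good. It can fail to
reach a good node of generation $J$ on which $y$ is constant in three ways.
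\begin{itemize}
\item It meets a node with $|\sigma_u|>1$. The intervals of such nodes do not
overlap, and $y$ has variation at least $2^{-|u|}\omega^3x$ on $I_u$. So this has
probability at most $\eps$.
\item It meets a node of the code which is not good. The $\delta_u$ along the
branch then sum to at least $1/2$. So this has probability at most
$2\av\delta\le1/4$.
\item It reaches a node of generation $J$ on which $y$ is not constant. There are
at most $V(y)$ such nodes, so this has probability at most
$2^{-J}\eps\omega^3x\le\eps$.
\end{itemize}
Hence at least $2^{J-1}$ nodes of generation $J$ are good and have $y$ constant on
their interval. At such a node $s_u=0$, and $\lfloor a_u\rfloor=y(t_u)$ because
$\omega^4m_J<1$. So the ruler coincides with $y$, which is therefore crossed at
least $m_J/2$ times there. Thus $L(y)\ge x/4$, proving (a) with $c_Q=\eps^4$. \qed

\subsection{Proof of Theorem \ref{T3}(b)}

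We first show that a triangular bump saves crossings. Let $0<\eps\le1$ and $g>0$,
let $m$ be a multiple of $4$, and put
\[
\alpha=\eps g^{4/3},\qquad b=\alpha m/(20g).
\]
Take a ruler $y$ with slope $|s|\le g$, height $a_t$ and count $\ell_t$. Its
\emph{tent} $y'$ follows the ruler with the same origin and slope $s+\alpha$, until
$\ell$ reaches $m/2$. It then follows the ruler with slope $s-\alpha$ from the
height it has reached. Write $a'_t$ and $\ell'_t$ for its height and total count.
Let $\rho$ be the first time at which $\ell=m$ or $|\ell'-\ell|\ge b$, and put
\[
G=\{|\ell'_\rho-\ell_\rho|<b\},\qquad \Delta=(m-\ell'_\rho)^+1_G .
\]

\begin{lmm}\label{Ltent}
There are absolute constants $c_1,C>0$ such that, if $g$ is small enough and
$g^{5/3}m$ is large enough in terms of $\eps$, then
\[
E\Delta\ge c_1\sqrt\alpha\,m,\qquad E\Delta^2\le C\alpha m^2 .
\]
\end{lmm}

\begin{proof}
Up to time $\rho$,
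\[
|a'_t-a_t-\alpha\min(\ell_t,m-\ell_t)|\le(g+3\alpha)(b+1)\le\alpha m/10 .
\]
So $|y'-y|\le\alpha m$ throughout, and $y'-y\ge\alpha m/8$ while
$m/4\le\ell\le m/2$. By (\ref{tanaka}),
\[
\ell'_\rho-\ell_\rho=M+O(gm),
\]
where $M$ is the martingale stopped at $\rho$. Let $A$ be the number of its
non-zero increments. Lemma \ref{Locc} gives $EA^2\le C\alpha^2m^4$. Hence $EM=0$
and $EM^2=4EA\le C\alpha m^2$, and $EM^4\le C\alpha^2m^4$ by Burkholder's
inequality.

For small $g$, the error $gm$ is negligible compared with both $\sqrt\alpha\,m$ and
$b$. This gives the bound on $E\Delta^2$. It also gives
\[
P(G^c)\le P(|M|\ge b/2)\le C\alpha m^2/b^2=Cg^{2/3}/\eps,
\]
which is as small as we like.

To bound $EA$ below, let $I$ run from the time $\ell$ reaches $m/4$ to the time it
reaches $m/2$, both stopped at $\rho$. For $1\le i\le\alpha m/8-1$, each crossing
of the shifted curve $y+i$ during $I$ is a non-zero increment of $M$. Different $i$
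give different times. Apply (\ref{tanaka}) to $y$ and $y+i$ on $I$, and use
optional stopping, which Lemma \ref{Locc} justifies. The expected number of these
crossings is at least $P(G)m/4-Cgm\ge m/8$. So $EA\ge c\alpha m^2$.

By H\"older's inequality,
\[
EM^-=\tfrac12E|M|\ge\tfrac12(EM^2)^{3/2}(EM^4)^{-1/2}\ge c\sqrt\alpha\,m .
\]
Finally $E\Delta\ge EM^--(EM^2\,P(G^c))^{1/2}-Cgm$, and the last two terms are
negligible.
\end{proof}

We now use a tent on every scale. The construction has constants $\eps$,
$\gamma\le1/4$, $K$, $g_0$ and $m_0$, which are chosen in that order. Here $K\ge16$
is a multiple of $4$, $g_0$ is small, and $m_0$ is a large integer. Put
\[
m_k=K^km_0,\qquad g_{k+1}=g_k-\gamma g_k^{5/3},\qquad f_k(s)=g_k+s^2/g_k .
\]
Then $g_k^{5/3}\le2g_{k+1}^{5/3}$, so $g_k^{5/3}m_k$ is increasing. Also $g_k$ is
of order $k^{-3/2}$, since the increments of $g_k^{-2/3}$ are of order $\gamma$.

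Define the \emph{cost} of a curve as $\frac14g_0L(y)+V(y)$. For a ruler of slope
$s$, let $\Gamma(j)$ be the least cost of a curve which runs from the start of the
ruler to the completion of its $j$-th crossing, and agrees with it at both ends.
This is subadditive when consecutive stretches of a ruler are joined. Using the
ruler itself and $|s|\le g_0/4+s^2/g_0$, we have
\begin{equation}\label{base}
\Gamma(j)\le j\big(f_0(s)-g_0/2\big)+1 .
\end{equation}

\begin{prp}\label{Pup}
The constants can be chosen so that the following holds for every $k$, every ruler
and every starting point of $H$. There is a variable $X_k\ge\Gamma(m_k)$,
determined by the walk up to the completion of the $m_k$-th crossing, with
\[
EX_k=m_kf_k(s),\qquad \Var X_k\le\big(g_k^{5/3}m_k\big)^2 .
\]
\end{prp}

\begin{proof}
For $k=0$ take $X_0=m_0f_0(s)$, using (\ref{base}) and $m_0\ge2/g_0$. Assume the
statement for all indices up to $k$, and write $g=g_k$ and $m=m_{k+1}$. It is
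enough to find $Y\ge\Gamma(m)$, determined by the walk up to the $m$-th crossing,
with
\begin{equation}\label{goal}
EY\le mf_{k+1}(s),\qquad (\Var Y)^{1/2}\le\tfrac12g^{5/3}m .
\end{equation}
We then obtain $X_{k+1}$ by adding a non-negative constant to $Y$.

\emph{Steep rulers.} If $|s|>g$, then $f_{k+1}(s)\ge f_k(s)$. Let $Y$ be the sum of
the variables $X_k$ for $K$ consecutive stretches of $m_k$ crossings. After
centring these are martingale differences, so (\ref{goal}) holds.

\emph{Stretches of arbitrary length.} For any ruler, put
$\Xi=\max_{j\le m}(\Gamma(j)-jf_k(s))^+$. We claim that
\begin{equation}\label{excess}
(E\Xi^2)^{1/2}\le CK^{-1/2}g^{5/3}m .
\end{equation}
Expand $j$ greedily into stretches of $m_k$ crossings, then of $m_{k-1}$
crossings, and so on, with a remainder of fewer than $m_0$.

The stretches of length $m_i$ that are used form a consecutive run among the
$m/m_i$ stretches into which the first $m$ crossings divide. By Doob's inequality,
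the largest sum of the centred variables $X_i-m_if_i(s)$ over such a run has $L^2$
norm at most
\[
4(m/m_i)^{1/2}g_i^{5/3}m_i\le4\cdot2^{k-i}K^{-(k+1-i)/2}g^{5/3}m .
\]
For $i<k$ the run has total length less than $m_{i+1}$, and
$f_i(s)-f_k(s)\le g_i-g_k\le(k-i)g_i^{5/3}$. So replacing $f_i$ by $f_k$ changes
the bound by at most $(k-i)(2/K)^{k-i}g^{5/3}m$. By (\ref{base}) the remainder
contributes at most $m_0(g_0-g_k)+1\le CK^{-1}g^{5/3}m$. Summing over $i$ proves
(\ref{excess}).

\emph{Shallow rulers.} Let $|s|\le g$, and form the tent. Suppose $\Delta>0$. The
two legs of the tent have counts $j_1,j_2$ with $j_1+j_2=m-\Delta$ and
$|j_1-j_2|\le3b$. Follow an optimal curve along each leg up to its last crossing,
and stay at the same height until the leg ends. Then jump to the endpoint of the
original ruler. The jump has size at most $|s|\Delta+3\alpha b+1$. Moreover
\begin{align*}
j_1f_k(s+\alpha)+j_2f_k(s-\alpha)
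&=(m-\Delta)\big(f_k(s)+\alpha^2/g\big)+2s\alpha(j_1-j_2)/g\\
&\le(m-\Delta)f_k(s)+\alpha^2m/g+6\alpha b .
\end{align*}
We have $f_k(s)-|s|\ge3g/4$, and $9\alpha b+1\le\alpha^2m/g$ when $m_0$ is large.
If $\Delta=0$ we use the original ruler instead. In both cases
\[
\Gamma(m)\le Y:=mf_k(s)-\tfrac34g\Delta+2\alpha^2m/g+\Xi_0+\Xi_1+\Xi_2 .
\]
Here $\Xi_0=(\Gamma(m)-mf_k(s))^+$. On $G$, the terms $\Xi_1,\Xi_2$ are the
corresponding excesses for the $j_1$ and $j_2$ crossings of the two legs, and off
$G$ they are zero. All these terms are determined by the walk up to the $m$-th
crossing of the original ruler. Each $\Xi_i$ is bounded by the variable $\Xi$ for
one of the three rulers. So Lemma \ref{Ltent} and (\ref{excess}) give
\begin{align*}
EY&\le mf_k(s)-\big(\tfrac34c_1\sqrt\eps-2\eps^2-CK^{-1/2}\big)g^{5/3}m,\\
(\Var Y)^{1/2}&\le C\big(\sqrt\eps+K^{-1/2}\big)g^{5/3}m .
\end{align*}
Choose $\eps$ small, put $\gamma=c_1\sqrt\eps/4$, and choose $K$ large. Since
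$f_{k+1}(s)\ge f_k(s)-\gamma g^{5/3}$, this gives (\ref{goal}). Last, choose $g_0$
and $m_0$ so that Lemma \ref{Ltent} applies for every $k$.
\end{proof}

To finish, choose $k$ with $m_k\le\sqrt x<m_{k+1}$. Divide the first $x$ crossings
of line $0$ into stretches of $m_k$, with a remainder of at most $\sqrt x$. The
least cost of each stretch lies in $[0,m_k]$. By Proposition \ref{Pup} with $s=0$,
its conditional mean given the earlier stretches is at most $m_kg_k$. By the
Azuma--Hoeffding inequality, the total exceeds $2xg_k$ with probability at most
$\exp(-cg_k^2\sqrt x)$. Since $g_k$ is of order $(\log x)^{-3/2}$, and $L+V$ is at
most $4/g_0$ times the cost, this proves (b). \qed

\section{Miscellaneous comments}\label{sec-misc}

\noindent{\bf 1.} We conjecture that the norm in Theorem \ref{T2} is unique, and
that
\[
\|(u,a)\|=E\,|a+\gamma_*uG|
\]
for a constant $\gamma_*>0$ and a standard Gaussian variable $G$. Our reason is
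only heuristic. Let $f(s)$ be the cost per crossing at slope $s$. Removing a
crossing at fixed endpoints saves $f-sf'$, and bending is penalized by $f''$. The
balance described in the introduction then suggests that $f$ decreases, per scale,
at a rate proportional to $(f-sf')^{4/3}(f'')^{-1/3}$. The family $f(s)=E|s+gG|$
solves this equation exactly, with $dg/dk$ proportional to $-g^{5/3}$. A proof
would need versions of both halves of Section \ref{sec-lt} with matching constants.

\medskip\noindent{\bf 2.} Our proofs use the Markov property of the exploration
process, and so cover the uniform model only. We expect the exponent $3/2$ for
every critical offspring distribution with light tails. For trees which converge
to an inhomogeneous continuum random tree with hubs, the width process has jumps
\cite{AMP}, and each hub is a shortcut across a positive fraction of a layer. The
argument above does not apply when such shortcuts occur on all scales, and we do
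not know the size of the layers in that case.

\end{document}
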